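\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Quest}{Question}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\es}{\varnothing}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}

\title{Open mappings with countable fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $n\geq 3$, an open mapping between $n$-manifolds with countable fibers need not be discrete, and that its branch set may have dimension $n-1$. Thus the theorem of \v{C}ernavskii and V\"ais\"al\"a does not extend from discrete to countable fibers. It fails already when each fiber has only finitely many accumulation points. We also show that every light open mapping between $n$-manifolds is a limit of open mappings with countable fibers, and we determine which homotopy classes of mappings between closed PL $n$-manifolds contain such a mapping. The examples are limits of towers of Fox completions with prescribed local monodromy.
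\end{abstract}

\maketitle

\section{Introduction}

By Sto\"ilow's theorem \cite{St}, an open mapping between surfaces that is \emph{light}, i.e.\ has totally disconnected fibers, is locally equivalent to a power map $z\mapsto z^k$. In particular it is \emph{discrete}, i.e.\ its fibers are discrete sets. In dimensions $n\geq 3$ the theory of open mappings $f\colon M\to N$ between $n$-manifolds divides according to the size of the fibers. We denote by $B_f$ the branch set of $f$, the set of points at which $f$ is not a local homeomorphism.

Suppose first that $f$ is discrete. By \v{C}ernavskii \cite{Ce} and V\"ais\"al\"a \cite{V}, the dimension of $B_f$ is at most $n-2$. Hence $f$ is locally the completion of a covering in the sense of Fox \cite{F}. By Berstein and Edmonds \cite{BE}, it then fits locally into a diagram
\begin{equation*}
\xymatrix{
& Y \ar[ld]_p \ar[rd]^q &\\
M \ar[rr]^f & & N }
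\end{equation*}
in which $q$ is the orbit map of the monodromy group and $p$ is the orbit map of a subgroup.

Suppose now only that $f$ is light. Then nothing of this structure survives. Wilson \cite{Wi} constructed light open mappings between $n$-manifolds whose fibers are Cantor sets, and Walsh \cite{Wa} showed that light open mappings of closed PL $n$-manifolds are restricted only by a condition on fundamental groups. In this article we consider the case that lies between the two.

\begin{Quest}\label{question}
Let $f\colon M\to N$ be an open mapping between $n$-manifolds, $n\geq 3$, all of whose fibers are countable. Is $f$ discrete? Is $\dim B_f\leq n-2$?
\end{Quest}

The study of open mappings with countable fibers goes back to Alexandroff \cite{Al}. He showed that they do not raise dimension and that they are local homeomorphisms on a dense open set. Thus $\dim B_f\leq n-1$, and a single dimension is at stake. We do not know who first asked Question \ref{question}, and to our knowledge it has not been answered.

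The known partial results are positive. A light open mapping is discrete if $\dim f(B_f)\leq n-2$, by Church and Hemmingsen \cite{CH}, or if it is sense-preserving, by Titus and Young \cite{TY}. A completed covering of infinite degree need not be discrete; see Montesinos \cite[Ex.\;10.6]{Mo}. Aaltonen \cite{Aa} proved, however, that a completed normal covering is discrete if it is an orbit map, by showing that it would otherwise have an uncountable fiber.

Our first main theorem gives a negative answer to both parts of Question \ref{question}.

\begin{Thm}\label{main}
For every $n\geq 3$ there is an open mapping $f\colon \R^n\to\R^n$ which is the identity outside the cube $(-1,1)^n$, maps this cube onto itself, and has the following properties:
\begin{itemize}
\item[(a)] every fiber of $f$ is compact and has only finitely many accumulation points, and hence is countable,
\item[(b)] $f$ is not discrete, and
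\item[(c)] $B_f$ separates $\R^n$ and $\dim B_f=n-1$.
\end{itemize}
\end{Thm}

Whyburn had conjectured that a light open mapping of a ball which is the identity on the boundary and preserves the interior is a homeomorphism. This holds for discrete mappings and was disproved in \cite{Wi}. By Theorem \ref{main} it fails for countable fibers as well.

\medskip
\noindent{\textbf{Approximation and existence.}} The behavior in Theorem \ref{main} is not exceptional. Open mappings with countable fibers are as plentiful as light open mappings.

\begin{Thm}\label{approx}
Let $\phi\colon M\to N$ be a light open mapping between topological $n$-manifolds, $n\geq 3$. Let $d$ be a metric on $N$ and $\eps\colon M\to(0,\infty)$ a continuous function. Then there is an open mapping $f\colon M\to N$ with countable fibers which is not discrete and satisfies $d(f(x),\phi(x))<\eps(x)$ for all $x\in M$.
\end{Thm}

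As a consequence, Walsh's existence theorem holds with countable fibers.

\begin{Cor}\label{homotopy}
A mapping $\phi\colon M\to N$ between closed connected PL $n$-manifolds, $n\geq 3$, is homotopic to an open mapping with countable fibers if and only if $\phi_*\pi_1(M)$ has finite index in $\pi_1(N)$.
\end{Cor}
\begin{proof}
If the index is finite, then $\phi$ is homotopic to a light open mapping by Walsh \cite{Wa}. We apply Theorem \ref{approx} with $\eps$ so small that $\eps$-close mappings are homotopic. Conversely, an open mapping $f\colon M\to N$ lifts to an open mapping into the connected cover of $N$ that corresponds to $f_*\pi_1(M)$. The image of the lift is open and compact. Hence this cover is compact and the index is finite.
\end{proof}

For example, there are open mappings with countable fibers from $S^4$ onto $\mathbb{C}P^2$, and null-homotopic ones from $S^n$ onto $S^n$ for $n\geq 3$. A discrete open mapping between closed connected oriented manifolds has non-zero degree, so neither example can be made discrete.

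\medskip
\noindent{\textbf{Local monodromy and the tree of a fiber.}} Our construction may be compared with the analysis of completed coverings in \cite{Aa}. There the points of a fiber are the branches of a tree of nested components, and discreteness amounts to the stabilization of the local monodromy. If the monodromy group is transitive on the fiber and stabilization fails, then the tree is perfect, and this is why the fiber is uncountable.

Here we attach sheets to a mapping by prescribing transpositions in its monodromy and taking Fox completions. Each new sheet has a fold, at which the mapping is not open. The fold is accompanied by pieces of other sheets that cover its image, and together they form a \emph{cell}. Inside each cell we move branch points next to the fold and repeat the construction on a smaller scale. The cells form a tree along which the local monodromy never stabilizes, so the limit is not discrete. No group acts transitively on this tree, and we can prune it by general position until at most $n$ of its branches lie over any one point.

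Some of the ingredients are old. Making a mapping open in infinitely many steps, with the help of arcs in general position, is the strategy of Wilson \cite{Wi} and Walsh \cite{Wa}. The reversal of a simplex in Section \ref{sheets} is a local form of Alexander's construction \cite{Ax}. Dragging branch curves to prescribed places is familiar from Heinonen and Rickman \cite{HR}. The pruning is modelled on Hurewicz's general position argument for finite-to-one mappings \cite{Hu}. What is new is the cell, which confines all further changes to an arbitrarily thin neighbourhood of a set of codimension one in the target. Apart from Corollary \ref{homotopy}, the proofs use only standard point-set and PL topology.

The article is arranged as follows. Section \ref{prel} contains general position lemmas and the notion of a box cover. In Section \ref{sheets} we describe the two operations that create sheets. In Section \ref{cells} we define cells and show how to use them, and in Section \ref{assembly} we construct them. In Sections \ref{tower}--\ref{fibers} we build the limit mapping and study it. Theorems \ref{main} and \ref{approx} are proved in Section \ref{proofs}.

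\tableofcontents

\section{Preliminaries}\label{prel}

Throughout, $n\geq 3$. Mappings are continuous, and manifolds are second countable Hausdorff spaces without boundary. We use the maximum norm in $\R^n$ and write $N_\eta(A)$ for the open $\eta$-neighbourhood of a set $A$.

\subsection{Boxes and open mappings}\label{boxes}

A \emph{box} $K\subset\R^n$ is a product of $n$ compact intervals of positive length. The endpoints of these intervals are the \emph{levels} of $K$, and $\partial K$ is the \emph{wall} of $K$. We denote by $\lambda K$ the dilate of $K$ about its center by the factor $\lambda$.

For $T\subset\R$ let $H(T)$ be the set of points of $\R^n$ having at least one coordinate in $T$. If $T$ contains the levels of $K$, then $\partial K\subset H(T)$. Since a point has only $n$ coordinates,
\begin{equation}\label{pigeon}
H(T_0)\cap\cdots\cap H(T_n)=\es \quad\text{if } T_0,\ldots,T_n \text{ are pairwise disjoint.}
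\end{equation}

A mapping $f$ is \emph{open at} $x$ if it maps every neighbourhood of $x$ onto a neighbourhood of $f(x)$. We use two standard facts on mappings between manifolds. First, if $f$ is proper and open and $O$ is a connected open set in the target, then every component of $f^{-1}(O)$ is mapped onto $O$. Second, let $f$ be a light mapping into $\R^n$ and $K$ a small box with $f(x)\in\Int K$. Then the $x$-component of $f^{-1}(\Int K)$ is relatively compact, and it shrinks to $x$ as $\diam K\to 0$. Its boundary is mapped into $\partial K$. If $f$ is also open, this component is mapped onto $\Int K$.

\subsection{PL mappings and general position}

We refer to \cite{RS} for PL topology. Let $U\subset\R^n$ be open. A mapping $g\colon U\to\R^n$ is \emph{non-degenerate} if it is affine and injective on each simplex of some triangulation of $U$. Such a mapping is discrete. An $n$-simplex is \emph{positive} or \emph{negative} according to the sign of the Jacobian on it, and $g$ is \emph{positive} on an open set if all $n$-simplices that meet this set are positive. If all $n$-simplices containing a point have the same sign, then $g$ is open near that point.

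A point is \emph{regular} if $g$ is a sense-preserving local homeomorphism at it. Where $g$ is positive, all points outside the $(n-2)$-skeleton are regular. A \emph{simple branch point} is a point near which $g$ is positive and topologically equivalent to the map $(z,u)\mapsto(z^2,u)$ of $\mathbb{C}\times\R^{n-2}$ near the origin.

\begin{Lem}\label{gp}
Let $\Omega$ be a connected open set of regular points of $g$, let $\Gamma$ be a closed polyhedron in $\Omega$ of dimension at most one, and let $F\subset\Omega$ be a finite set with at least two points on which $g$ is injective. Then there is a polygonal arc $\alpha\subset\Omega$ with endpoints in $F$ such that $F\subset\alpha$, $\alpha\cap\Gamma\subset F$, and $g|\alpha$ is injective.
\end{Lem}
\begin{proof}
Take a path in $\Omega$ through the points of $F$ and a compact polyhedral neighbourhood $C\subset\Omega$ of it. Since $n\geq3$, an arbitrarily small perturbation of the image path, fixed at the times of the visits to $F$, is a polygonal arc that meets $g(\Gamma\cap C)$ only in $g(F)$. A sufficiently small perturbation lifts to a path in $C$ through the points of $F$.
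\end{proof}

A \emph{flat disc} is the image of a convex $(n-1)$-dimensional polytope under a PL homeomorphism of $\R^n$.

\begin{Lem}\label{thicken}
Let $\alpha\subset\R^n$ be a polygonal arc and $\Gamma$ a finite union of polygonal arcs such that $\alpha\cap\Gamma$ is finite. Then every neighbourhood of $\alpha$ contains a flat disc $\Delta$ with $\alpha\subset\partial\Delta$ and $\Delta\cap\Gamma=\alpha\cap\Gamma$.
\end{Lem}
\begin{proof}
After a PL homeomorphism of $\R^n$ we may assume that $\alpha$ is a segment. Choose a hyperplane through $\alpha$ which contains no edge of $\Gamma$ that meets $\alpha$ and is not collinear with it. In this hyperplane take a thin rectangular parallelepiped having $\alpha$ as an edge.
\end{proof}

\subsection{Box covers}

In this section we introduce the covers by which we control all changes of a mapping. Let $U\subset\R^n$ be a non-empty bounded open set.

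\begin{Def}
A \emph{box cover} of a mapping $\phi\colon U\to\R^n$ is a sequence $(U_j,K_j)_{j\in\N}$ such that
\begin{itemize}
\item[(1)] $(U_j)$ is a locally finite cover of $U$ by connected open sets that are relatively compact in $U$,
\item[(2)] $K_j$ is a box and $\phi(U_j)=\Int K_j$, and
\item[(3)] $\diam U_j\to0$ and $\diam K_j\to 0$.
\end{itemize}
\end{Def}

We write $j\sim l$ if $U_j\cap U_l\neq\es$, and we put $U_j^*=\bigcup_{l\sim j}U_l$. This is a finite union. Every $y\in\partial K_j$ is the image of a point of $\overline{U_j}$, and that point lies in some $U_l$. Hence
\begin{equation}\label{wall}
\partial K_j\subset\bigcup_{l\sim j}\Int K_l .
\end{equation}

\begin{Lem}\label{exist}
Let $\phi\colon U\to\R^n$ be light and open outside a compact set $C\subset U$, possibly empty. Suppose that $C$ is covered by finitely many connected open sets, relatively compact in $U$, each of which is mapped onto the interior of a box. Then these sets belong to a box cover of $\phi$. The boxes of the other members may be taken as small as we please, and so that their doubles $2K_j$ lie in a given open set containing $\phi(U)$.
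\end{Lem}
\begin{proof}
By Section \ref{boxes}, each point of $U\setminus C$ has arbitrarily small connected neighbourhoods that are mapped onto interiors of small boxes. Exhaust $U$ by compact sets $X_k\subset\Int X_{k+1}$, starting from empty sets. Cover the part of $X_{k+1}\setminus\Int X_k$ that is not yet covered by finitely many such neighbourhoods which avoid $X_{k-1}$ and which, together with their boxes, have diameter less than $1/k$.
\end{proof}

\begin{Def}
A mapping $f\colon U\to\R^n$ \emph{follows} the box cover $(U_j,K_j)$ if for every $x\in U$ there is an index $j$ with $x\in U_j^*$ and $f(x)\in 2K_j$. It \emph{fills} the cover if $K_j\subset f(U_j^*)$ for every $j$.
\end{Def}

\begin{Lem}\label{glue}
Let $\phi$ be a mapping into $\R^n$ defined on a neighbourhood of $\overline U$, and let $f\colon U\to\R^n$ follow a box cover of $\phi|U$. Extend $f$ by $\phi$ outside $U$. Then $f$ is continuous and $|f-\phi|\leq3\sup_j\diam K_j$. If $f$ also fills the cover, then $f$ is open at every point of $\partial U$ at which $\phi$ is open.
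\end{Lem}
\begin{proof}
Let $x\in U$, and choose $l\sim j$ with $x\in U_l$ and $f(x)\in2K_j$. The boxes $K_j$ and $K_l$ meet, so
$$|f(x)-\phi(x)|\leq 2\diam K_j+\diam K_l.$$
As $x$ tends to $\partial U$, both indices tend to infinity. This proves the first two claims.

Let $x_0\in\partial U$ and let $O$ be a neighbourhood of $x_0$. Each $U_j^*$ is relatively compact in $U$, and $\diam U_j^*\to0$. Hence there is a neighbourhood $O'\subset O$ of $x_0$ such that $U_j^*\subset O$ whenever $U_j$ meets $O'$. If $f$ fills the cover, then $\phi(U_j)\subset f(O)$ for these $j$. Thus $\phi(O')\subset f(O)$.
\end{proof}

\section{Sheets and cells}

\subsection{Sheets}\label{sheets}

Let $K$ be a box. Its \emph{double} $\widehat K$ is the PL $n$-sphere obtained by gluing two copies $K^+$ and $K^-$ of $K$ along their walls. We orient $\widehat K$ so that the projection $\pi\colon\widehat K\to K$ preserves orientation on $K^+$ and reverses it on $K^-$. We describe two ways of inserting $\widehat K$ into a non-degenerate mapping $g\colon U\to\R^n$. Both produce a non-degenerate mapping on the same domain. In both cases the copy of $K^-$ in the domain is called a \emph{pole}.

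\smallskip
\noindent\emph{Reversing a simplex.} Let $\tau$ be a negative $n$-simplex with image $\tau'=g(\tau)\subset\Int K$. Removing from $\widehat K$ the interior of the copy of $\tau'$ in $K^+$ leaves a PL ball. Choose a PL homeomorphism $\theta$ of $\tau$ onto this ball with $\pi\circ\theta=g$ on $\partial\tau$, and replace $g|\tau$ by $\pi\circ\theta$.

The boundary values are unchanged, but points of $\tau$ near $\partial\tau$ now go to the outside of $\tau'$. Hence the new mapping is positive on $\Int\tau$ outside the pole. The copy of $\Int K\setminus\tau'$ in $K^+$ consists of regular points. We call it the \emph{collar} of $\tau$.

\smallskip
\noindent\emph{Attaching a sheet.} A \emph{slit} is a compact set $\Delta\subset U$ of regular points which $g$ maps homeomorphically onto a flat disc. Suppose that $g(\Delta)\subset\Int K$. Let $X$ be a small PL ball, containing $\Delta$ in its interior, which $g$ embeds into $\Int K$. Cut $X$ along $\Delta$, cut $K^+$ along $g(\Delta)$, and glue the sides crosswise. Over $g(X)\setminus g(\partial\Delta)$ this replaces the trivial two-sheeted covering formed by $X$ and $K^+$ by the covering whose monodromy around $g(\partial\Delta)$ is the transposition. The glued space is its Fox completion.

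After cutting, $X$ is a ball with an open ball removed, and $\widehat K$ is a ball. Hence the glued space is a PL ball with boundary $\partial X$. We identify it with $X$ by a PL homeomorphism that is the identity on $\partial X$. The mappings $g$ and $\pi$ together define a new mapping on $X$, with the old boundary values and with image $K$. It is positive outside the pole. The points of $\partial\Delta$, which are now identified with their copies in $K^+$, are simple branch points. We continue to speak of subsets of $X\setminus\Delta$ and of $K^+\setminus g(\Delta)$ as subsets of $U$.

\subsection{Cells}\label{cells}

A mapping is not open on the boundary of a pole. In this section we describe the additional data that allow us to repair this on an arbitrarily small scale.

A \emph{panelling} of a box $K$ is a subdivision of the faces of $K$ into finitely many $(n-1)$-dimensional boxes with disjoint relative interiors. These are called \emph{panels}.

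\begin{Def}\label{cell}
A \emph{cell} of a mapping $g$ is a bounded open set $Q$ on which $g$ is non-degenerate, together with a panelled box $K=K_Q$ and the following polyhedra in $Q$.
\begin{itemize}
\item[(C1)] A ball $D$, the \emph{pole}, which $g$ maps homeomorphically onto $K$, reversing orientation. The mapping $g$ is positive on $Q\setminus D$. There is a section $s_0$ of $g$ over a neighbourhood of $\partial K$ in $K$ whose image meets $D$ exactly in $\partial D$ and, together with $D$, is a neighbourhood of $D$.
\item[(C2)] Pairwise disjoint sets $P_q$ of regular points, one for each panel $q$, such that $g$ maps $P_q$ homeomorphically onto $q$.
\item[(C3)] Pairwise disjoint arcs $\gamma_q$ from $\partial D$ to $P_q$, which meet $D$ and the sets $P_{q'}$ only at their endpoints. All interior points of $\gamma_q$ are regular, except for one simple branch point. This point divides $\gamma_q$ into two halves, which $g$ maps homeomorphically onto the same polygonal arc $\beta_q$. The final point of $\beta_q$ is in the relative interior of $q$, and the rest of $\beta_q$ is in $\Int K$.
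\end{itemize}
The set $D\cup\bigcup_q(P_q\cup\gamma_q)$ is the \emph{core} of the cell.
\end{Def}

The core is mapped onto $K$. It collapses to a point, so its regular neighbourhoods are PL balls.

\begin{Prop}\label{join}
Let $Q$ be a cell of $g$ with pole $D$ and box $K$. For every sufficiently small $t>0$ there is a discrete mapping $\phi\colon Q\to g(Q)$ such that
\begin{itemize}
\item[(a)] $\phi=g$ on $D$ and outside a compact subset of $Q$,
\item[(b)] $\phi$ is open on $Q\setminus\partial D$, and near each point it is the composition of $g$ with a homeomorphism, and
\item[(c)] every $x\in\partial D$ has a connected open neighbourhood $U_x$, relatively compact in $Q$, which $\phi$ maps onto the open cube $N_t(\{g(x)\})$.
\end{itemize}
\end{Prop}

\begin{proof}
Since $P_q$ consists of regular points, $g$ has a section $s_q$ over a neighbourhood $O_q$ of $q$ with $s_q(q)=P_q$. We may assume that the sets $s_q(O_q)$ and the image of $s_0$ are pairwise disjoint and relatively compact in $Q$. Let $c$ be the center of $K$. For small $\delta>0$ put
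$$G_q=\{c+\lambda(y-c): y \text{ in the relative interior of } q,\ 1-\delta<\lambda<1\}.$$
These are pairwise disjoint convex open subsets of $\Int K$, and $q\subset\overline{G_q}$. We fix $\delta$ so small that $s_0$ and $s_q$ are defined near $\overline{G_q}\cap\Int K$ and the following holds. The set $\beta_q'=\beta_q\cap(1-\delta)K$ is an initial subarc of $\beta_q$. It meets the wall of $(1-\delta)K$ only at its final point $z_q$, and $z_q$ lies over the relative interior of $q$. The subarc $\gamma_q'\subset\gamma_q$ over $\beta_q'$ has the endpoints $s_0(z_q)$ and $s_q(z_q)$.

The arc $\gamma_q'$ is a component of $g^{-1}(\beta_q')$. Let $W_q\subset\Int K$ be a thin connected open neighbourhood of $\beta_q'$, and let $\widetilde W_q$ be the component of $g^{-1}(W_q)$ that contains $\gamma_q'$. If $W_q$ is thin enough, then $\widetilde W_q$ is close to $\gamma'_q$ and $g\colon\widetilde W_q\to W_q$ is proper of degree two. Moreover, the part of $W_q$ outside $(1-\delta)K$ then lies in $G_q$ and close to $z_q$, and the two points of $\widetilde W_q$ over a point $y$ of this part are $s_0(y)$ and $s_q(y)$. Put
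$$E_q=\widetilde W_q\cup s_0(G_q)\cup s_q(G_q),\qquad E_q'=W_q\cup G_q .$$
The sets $E_q$ are open, pairwise disjoint and disjoint from $D$, and $g\colon E_q\to E_q'$ is a proper open mapping onto a connected open subset of $\Int K$. The set $E_q$ contains a simple branch point. Since $n\geq3$, it follows that infinitely many points of $E_q'$ have exactly one preimage in $E_q$.

Let $t$ be so small that $N_t(q)\subset O_q$ for every panel $q$, and that $2t$ is less than every side of $K$. Choose a finite set $F_q\subset G_q$ with $q\subset N_t(F_q)$. Since $E_q'$ is connected, there is a compactly supported homeomorphism $h_q$ of $E_q'$ such that each point of $h_q^{-1}(F_q)$ has exactly one preimage in $E_q$. Define $\phi=h_q\circ g$ on $E_q$, and $\phi=g$ elsewhere. By properness, $\phi$ differs from $g$ only on compact subsets of the sets $E_q$. Thus $\phi$ is a discrete mapping into $g(Q)$ satisfying (a) and (b).

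To prove (c), let $x\in\partial D$, let $q$ be a panel containing $g(x)$, and put $V=N_t(\{g(x)\})$. The convex set $V\cap G_q$ contains a point of $F_q$, and this point has only one $\phi$-preimage in $E_q$. Every component of
$$C_1=E_q\cap\phi^{-1}(V\cap G_q)$$
is mapped onto $V\cap G_q$ and so contains this preimage. Hence $C_1$ is connected. If $y\in G_q$ is close to $g(x)$, then $y$ is outside the support of $h_q$, and so $s_0(y)$ and $s_q(y)$ belong to $C_1$. Therefore the closure of $C_1$ contains both $x$ and $s_q(g(x))$.

The sets $C_2=D\cap g^{-1}(V)$ and $C_3=s_q(V\setminus\Int K)$ are connected and contain $x$ and $s_q(g(x))$, respectively. They are disjoint from all the sets $E_{q'}$, so $\phi=g$ on them. Thus $C_1\cup C_2\cup C_3$ is a connected set which contains $x$ and which $\phi$ maps onto $V$. It lies in an open set $Q_0$ that is relatively compact in $Q$. We let $U_x$ be the $x$-component of $Q_0\cap\phi^{-1}(V)$.
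\end{proof}

\subsection{Existence of cells}\label{assembly}

In this section we show that a mapping with a box cover can be replaced by one that is positive outside a family of disjoint small cells.

\begin{Prop}\label{assemble}
Let $(U_j,K_j)$ be a box cover of $\phi\colon U\to\R^n$, let $T\subset\R$ be countable, and let $\eps>0$. Then there are a non-degenerate mapping $g\colon U\to\R^n$ that follows the cover and a family of cells $Q$ of $g$ with pairwise disjoint closures, each labelled by an index $j$ called its \emph{type}, such that
\begin{itemize}
\item[(a)] $g$ is positive outside the poles of the cells,
\item[(b)] each $j$ is the type of only finitely many cells, and of at least one cell $Q$ with $K_j\subset\Int K_Q$,
\item[(c)] a cell $Q$ of type $j$ satisfies
$$\overline Q\subset U_j^*,\quad \diam Q<\eps,\quad g(\overline Q)\subset\Int 2K_j,\quad \partial K_Q\subset\bigcup_l\Int K_l,$$
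\item[(d)] no level of a box $K_Q$ belongs to $T$, and the boxes of distinct cells have no level in common.
\end{itemize}
\end{Prop}

The difficulty is a circularity. The wall of every new sheet has to be covered by other new sheets, which have walls of their own. We break the circle by making all sheets of one type parallel, so that a single sheet can serve the corresponding panels of all of them.

\begin{proof}
We choose countably many boxes below, and each can be varied slightly. We choose them one after another so that (d) holds, and do not mention this again.

\smallskip
\noindent\emph{Step 1: removing the negative simplices.}
Choose compact connected sets $L_j\subset U_j$ that cover $U$ and satisfy $L_j\cap L_l\neq\es$ whenever $j\sim l$. Triangulate $U$ so finely that every simplex meeting $L_j$ lies in $U_j$. Let $V_j$ be the union of the open stars of the open simplices that meet $L_j$. Then $V_j$ is a connected open union of open simplices, and $L_j\subset V_j\subset\overline{V_j}\subset U_j$. Perturb the values of $\phi$ at the vertices and extend affinely. Since boxes are convex, we obtain a non-degenerate mapping $g$ with $g(\overline{V_j})\subset\Int K_j$ for all $j$.

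For each negative $n$-simplex $\tau$ choose a box $K_\tau$ that contains $\tau'=g(\tau)$ in its interior and that lies in $\Int K_j$ for every $j$ with $\Int\tau\subset V_j$. Fix one such $j$ as the type of $\tau$. Reverse $\tau$ using $K_\tau$.

We denote the resulting mapping again by $g$. It is positive outside the poles, and $g(V_j)\subset\Int K_j$. The set $R_j$ of regular points in $V_j$ is obtained from $V_j$ by removing finitely many disjoint PL balls and a closed set of dimension at most $n-2$. Hence $R_j$ is connected. If $j\sim l$, then $V_j\cap V_l$ contains an open $n$-simplex, and so $R_j\cap R_l\neq\es$.

\smallskip
\noindent\emph{Step 2: panels and sheets.}
For distinct $j\sim l$ choose a point $m_{jl}=m_{lj}\in R_j\cap R_l$. For each reversed simplex $\tau$ choose a point $m_\tau$ in its collar. We may assume that the images of these points lie on none of the countably many walls $\partial K_j$ and $\partial K_\tau$. Let $M_l\subset R_l$ be the finite set consisting of the points $m_{jl}$ and of the points $m_\tau$ with $\tau$ of type $l$.

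Let $y\in\partial K_j$. By \eqref{wall} there is $l\sim j$ with $y\in\Int K_l$, and clearly $l\neq j$. If instead $y\in\partial K_\tau$, let $l$ be the type of $\tau$. In both cases $R_l\setminus g^{-1}\{y\}$ is connected and contains $M_l$. Hence $M_l$ lies in a compact connected subset of $R_l$ whose image avoids a neighbourhood of $y$.

By compactness of the walls, we can therefore panel the boxes $K_j$ and $K_\tau$ so that to each panel $p$ there belong an index $l=l(p)$, chosen as above, and a box $Z_p$ with the following properties:
\begin{itemize}
\item[(i)] $p\subset\Int Z_p$ and $Z_p\subset\Int K_l$,
\item[(ii)] $M_l$ lies in a single component $\Omega_p$ of $R_l\setminus g^{-1}(Z_p)$, and
\item[(iii)] $\diam Z_p$ is less than every side of every box $K_l\cap K_k$ with $k\sim l$.
\end{itemize}
Panels of different boxes are regarded as different.

For each panel $p$ we introduce a sheet $S=S_p$ of type $l(p)$, and we put $Z_S=Z_p$ and $\Omega_S=\Omega_p$. For each $j$ we introduce one further sheet $S$ of type $j$, with $Z_S=\es$ and $\Omega_S=R_j$. There are finitely many sheets of each type. To a sheet $S$ of type $j$ we assign the box
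$$K_S=\lambda_SK_j,\qquad 1<\lambda_S<2,$$
panelled by the dilates of the panels of $K_j$. We take the numbers $\lambda_S$ distinct, and so close to $1$ that the dilate of each panel $p$ remains in $\Int Z_p$. The sheets will be attached in Step 4.

An \emph{owner} is a sheet or a reversed simplex. A \emph{link} is a pair $e=(A,q)$, where $A$ is an owner and $q$ is a panel of $K_A$. The panel $q$ is a dilate of, or equal to, one of the panels $p$ above. We call $H=S_p$ the \emph{host} of the link, and we let $P_e$ be the copy of $q$ in $K_H^+$. Note that $H\neq A$. The panels of different links with the same host lie on the walls of strictly nested boxes, so they are disjoint.

\smallskip
\noindent\emph{Step 3: arcs in the target.}
Let $e=(A,q)$ be a link whose host $H$ has type $l$. If $A=\tau$ is a reversed simplex, put $m=m_\tau$ and $G_e=\Int K_\tau\setminus\tau'$. If $A$ is a sheet of type $j$, put $m=m_{jl}$, and let $G_e$ be the set obtained from the open box $\Int K_A\cap\Int K_l$ by removing $Z_A$ and the panels of the other links with host $H$.

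We claim that $G_e$ is connected. This is clear in the first case. In the second case, by (iii) all sides of $Z_A$ are shorter than those of the open box, so the removal of $Z_A$ leaves a connected set. Each of the removed panels either misses $K_A$ or is a compact convex subset of the open box. It also misses $K_j$, and hence $Z_A$. The removal of finitely many such disjoint sets preserves connectedness. This proves the claim.

In both cases $G_e$ contains $g(m)$, and it contains all points of $\Int K_A$ that are close to $q$. Choose a polygonal arc $\beta_e$ that starts very close to $g(m)$, ends in the relative interior of $q$, and lies in $G_e$ except for its final point. Choosing these arcs one after another in general position, we make them pairwise disjoint.

Let $x_e\in\Omega_H$ be the point close to $m$ that lies over the initial point of $\beta_e$. If $A$ is a reversed simplex, let $\sigma_e$ be the lift of the whole arc $\beta_e$ to the closure of its collar. If $A$ is a sheet, let $\sigma_e\subset\Omega_A\cap\Omega_H$ be the lift from $x_e$ of a short initial segment of $\beta_e$, and let $x_e'$ be its other endpoint. The arcs $\sigma_e$ form a locally finite disjoint family.

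\smallskip
\noindent\emph{Step 4: attaching the sheets.}
For a sheet $S$, let $F_S\subset\Omega_S$ consist of the points $x_e$ of the links with host $S$ and the points $x_e'$ of the links with owner $S$. We say that these links \emph{involve} $S$. The mapping $g$ is injective on $F_S$, and the sets $F_S$ are pairwise disjoint.

By Lemma \ref{gp} we can choose, one after another, pairwise disjoint arcs $\alpha_S\subset\Omega_S$ containing $F_S$ such that
\begin{itemize}
\item[(iv)] $g$ is injective on $\alpha_S$,
\item[(v)] $\alpha_S$ meets the arcs $\sigma_e$ only in $F_S$, and
\item[(vi)] if $e$ involves $S$, then $\alpha_S\cap g^{-1}(\beta_e)$ is the single point of $F_S$ that belongs to $e$.
\end{itemize}
Since $g$ is injective near $\alpha_S$, Lemma \ref{thicken} gives pairwise disjoint slits $\Delta_S\subset\Omega_S$ with $\alpha_S\subset\partial\Delta_S$ that also satisfy (v) and (vi). Choose pairwise disjoint balls $X_S\subset\Omega_S$ around the slits, such that $X_S$ meets $\sigma_e$ only if $e$ involves $S$. Attach $\widehat{K_S}$ along $\Delta_S$ inside $X_S$, for every $S$. The family $(X_S)$ is locally finite, so we obtain a non-degenerate mapping on $U$, which we again call $g$. It is positive outside the poles $D_A$ of the owners $A$. Every point $x$ lies in some $V_j$ with $g(x)\in2K_j$, so $g$ follows the cover.

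\smallskip
\noindent\emph{Step 5: the cells.}
Let $e=(A,q)$ be a link with host $H$. The image of $\Delta_H$ avoids $Z_H\supset q$, so $P_e$ consists of regular points. The point $x_e\in\partial\Delta_H$ is now a simple branch point, and $\beta_e$ has two lifts starting from it.

The first lift is the copy of $\beta_e$ in $K_H^+$. By (vi) it is regular after its initial point, and it ends on $P_e$. The second lift begins with $\sigma_e$. If $A$ is a reversed simplex, then $\sigma_e$ is the whole lift and ends on $\partial D_A$. If $A$ is a sheet, then $\sigma_e$ ends at the simple branch point $x_e'\in\partial\Delta_A$, and we continue from there along the copy of the rest of $\beta_e$ in $K_A^+$, again up to $\partial D_A$.

In the last case we remove the passage through $x_e'$. The regular points in a small connected neighbourhood of $x_e'$ form a connected set. By Lemma \ref{gp} we can reroute the second lift through this set, keeping $g$ injective on it. We change $\beta_e$ and the first lift accordingly. The change is as small as we please and takes place away from $g(\Delta_H)$, so all the other properties are preserved.

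Let $\gamma_e$ be the union of the two lifts. The arcs $\gamma_e$ are pairwise disjoint, because their images are. The arc $\gamma_e$ meets poles and sets $P_{e'}$ only at its endpoints. Indeed, the sets $P_{e'}$ that lie in $K_A^+$ are over $Z_A$, those in $K_H^+$ are over the panels of the links with host $H$, and $G_e$ avoids all of these. Thus the sets
$$C_A=D_A\cup\bigcup_{e=(A,q)}(P_e\cup\gamma_e)$$
are pairwise disjoint and satisfy (C1)--(C3) in every sufficiently small neighbourhood. If $A$ has type $j$, then $C_A\subset U_j^*$ and $g(C_A)=K_A\subset\Int2K_j$. Moreover, $\partial K_A$ is covered by boxes $Z_p$, and hence by the interiors of the boxes $K_l$.

Choose pairwise disjoint regular neighbourhoods $Y_A\subset U_j^*$ of the cores $C_A$ with $g(Y_A)\subset\Int2K_j$. These are PL balls, and they form a locally finite family. Precompose $g$ in each $Y_A$ with a PL homeomorphism, fixed on $\partial Y_A$, after which the core has diameter less than $\eps$. The new mapping still follows the cover. Small open neighbourhoods of the new cores are the required cells.
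\end{proof}

\section{Existence of open mappings with countable fibers}

Theorems \ref{main} and \ref{approx} are consequences of the following local result.

\begin{Thm}\label{local}
Let $U\subset\R^n$ be a bounded open set and $(U_j,K_j)$ a box cover of a mapping $\phi\colon U\to\R^n$. Then there is an open mapping $f\colon U\to\R^n$ which follows and fills the cover and has the following properties:
\begin{itemize}
\item[(a)] every fiber of $f$ has only finitely many accumulation points in $U$,
\item[(b)] $f$ is not discrete, and
\item[(c)] $B_f$ is nowhere dense, and $f$ is a sense-reversing homeomorphism on some non-empty open set.
\end{itemize}
\end{Thm}

The proof has three parts. We construct $f$ in Section \ref{tower}, show in Section \ref{openness} that it is open but not discrete, and count the accumulation points of its fibers in Section \ref{fibers}.

\subsection{The tower of cells}\label{tower}

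Apply Proposition \ref{assemble} to the given cover. We obtain a mapping $g_0\colon U\to\R^n$ and a countable family of cells. We shall treat the cells one at a time. The treatment of a cell changes the mapping only in that cell, and it creates there a new box cover and countably many new cells, its \emph{children}. Using a diagonal enumeration, we arrange that every cell ever created is treated. Let $Q_i$ be the cell treated in step $i\geq1$, and let $g_i$ be the resulting mapping.

Each cell $Q$ is created from some box cover. If this cover has the boxes $K_l$ and $Q$ has type $j$, we put
$$A_Q=2K_j,\qquad I_Q=\bigcup_l\Int K_l .$$
By Proposition \ref{assemble}(c), $\partial K_Q\subset I_Q\cap\Int A_Q$. Each cell $Q$ will have a finite set $T_Q\subset\R$ which contains the levels of $K_Q$, and these sets will be pairwise disjoint. At any moment only countably many numbers have been used, and we call the others \emph{fresh}.

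\smallskip
\noindent\emph{Step $i$.} Let $Q=Q_i$, and let $D$ be its pole. The mapping has not been changed on $Q$ since $Q$ was created, so $Q$ is a cell of $g_{i-1}$. Choose $\eta_i>0$ such that
\begin{itemize}
\item[(T1)] $\eta_i\leq2^{-i}$, and $\eta_i\leq\eps_k$ for all $1\leq k<i$, where the numbers $\eps_k$ are defined below,
\item[(T2)] $N_{\eta_i}(\partial K_Q)\subset I_Q\cap\Int A_Q$, and
\item[(T3)] $N_{\eta_i}(\partial K_Q)$ misses the center of $K_Q$, and it misses the box $K_j$ of the type of $Q$ if $K_j\subset\Int K_Q$.
\end{itemize}
Apply Proposition \ref{join} with some $t<\eta_i/10$, and denote the resulting mapping by $\phi_Q$. Choose finitely many of the sets $U_x$ that cover $\partial D$. Cover the union of their closures by finitely many relatively compact subsets of $Q$, each of which meets this union and is a component of $\phi_Q^{-1}(\Int K)$ for a box $K$ with fresh levels and with diameter less than $t$. Let $U_Q$ be the union of these components, and put $\Sigma_Q=\partial U_Q$. Let $T_Q$ consist of the levels of these boxes and of $K_Q$. Then $\overline{U_Q}$ is a compact subset of $Q$, $\partial D\subset U_Q$, and
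\begin{equation}\label{thin}
\phi_Q(\overline{U_Q})\subset N_{3t}(\partial K_Q),\qquad \phi_Q(\Sigma_Q)\subset H(T_Q).
\end{equation}

By Lemma \ref{exist}, the chosen sets $U_x$ belong to a box cover of $\phi_Q|U_Q$ whose boxes have diameter at most $2t$. By \eqref{thin}, the doubles of these boxes lie in $N_{\eta_i}(\partial K_Q)$. Apply Proposition \ref{assemble} to this cover, with $\eps=\eta_i$ and with $T$ the set of all numbers used so far. The cells so obtained are the children of $Q$. Let $g_i$ be the mapping so obtained on $U_Q$, and put $g_i=\phi_Q$ on $Q\setminus U_Q$ and $g_i=g_{i-1}$ outside $Q$. By Lemma \ref{glue}, $g_i$ is continuous. For every child $Q'$ of $Q_i$ we have
\begin{equation}\label{child}
\diam Q'<\eta_i,\qquad A_{Q'}\subset N_{\eta_i}(\partial K_{Q_i})\subset A_{Q_i}.
\end{equation}

It remains to define $\eps_i$. For a cell $C\in\{Q_1,\ldots,Q_i\}$, let $S_i(C)$ be the closure of the union of the walls $\partial K_Q$, where $Q\subset C$ ranges over the cells that exist after step $i$. This is a compact subset of $A_C$.

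\begin{Lem}\label{empty}
If $C_0,\ldots,C_n\in\{Q_1,\ldots,Q_i\}$ are pairwise disjoint, then $S_i(C_0)\cap\cdots\cap S_i(C_n)=\es$.
\end{Lem}
\begin{proof}
Apart from $C$ itself, the cells that enter into $S_i(C)$ are the children of the finitely many treated cells $Q\subset C$. Consider a sequence of distinct children of one such $Q$. Their types $j$ tend to infinity. Hence the corresponding sets $U_j$ approach $\Sigma_Q$, and the diameters of the boxes $2K_j$ tend to zero. Therefore the walls of these children accumulate only on $\phi_Q(\Sigma_Q)$.

By \eqref{thin} we conclude that $S_i(C)\subset H(T(C))$, where $T(C)$ is the set of all numbers assigned so far to cells contained in $C$. The sets $T(C_0),\ldots,T(C_n)$ are pairwise disjoint, and \eqref{pigeon} applies.
\end{proof}

By Lemma \ref{empty} and compactness, we may choose $\eps_i>0$ so that
\begin{equation}\label{apart}
N_{\eps_i}(S_i(C_0))\cap\cdots\cap N_{\eps_i}(S_i(C_n))=\es
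\end{equation}
for each of the finitely many such tuples. This completes step $i$.

\smallskip
Any two cells are disjoint or nested. Let $\Lambda$ be the set of points that belong to infinitely many cells. Every cell has children, and their closures are compact subsets of it. Hence $\Lambda\neq\es$. By \eqref{child} and (T1), the cells that contain a point of $\Lambda$ form a chain whose diameters tend to zero. Thus the points of $\Lambda$ are the branches of the tree of cells.

\begin{Lem}\label{limit}
The mappings $g_i$ converge uniformly to a mapping $f\colon U\to\R^n$, and the following statements hold.
\begin{itemize}
\item[(a)] $f(Q)\subset A_Q$ for every cell $Q$, and $f=\phi_Q$ on $Q\setminus U_Q$.
\item[(b)] If $x\in\Lambda\cap Q_i$, then $f(x)\in N_{\eta_i}(\partial K_{Q_i})$.
\item[(c)] The mapping $f$ follows the given box cover and every box cover chosen in the construction. For each of these covers, $K_j\subset f(U_j^*\setminus\Lambda)$ for all $j$.
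\end{itemize}
\end{Lem}
\begin{proof}
When a cell $Q$ is created, it is mapped into $A_Q$. Its treatment preserves this property, by Proposition \ref{join} and (T2). By \eqref{child}, so do all later steps.

For any $\delta>0$, only finitely many of the covers contain a box of diameter larger than $\delta$. Each cover has only finitely many such boxes, and each type has only finitely many cells. Hence $\diam A_{Q_i}\to0$. Let $m>i$. The mappings $g_m$ and $g_i$ differ only in cells $Q_k$, $k>i$, that already exist after step $i$. On such a cell both take their values in $A_{Q_k}$. Therefore the convergence is uniform and $f(Q)\subset A_Q$. After the treatment of $Q$, all changes in $Q$ occur in its children, which lie in $U_Q$. This proves (a).

A point of $\Lambda\cap Q_i$ belongs to a child of $Q_i$. So (b) follows from (a) and \eqref{child}.

Consider one of the covers. Outside the cells created from it, $f$ agrees with the mapping given by Proposition \ref{assemble}, which follows the cover. A cell of type $j$ lies in $U_j^*$ and is mapped into $2K_j$. Thus $f$ follows the cover.

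Finally, given $j$, take a cell $Q$ of type $j$ with $K_j\subset\Int K_Q$, and let $D$ be its pole. The mapping $\phi_Q$ sends $D$ onto $K_Q$. By (T3) and \eqref{thin}, the part of $D$ over $K_j$ is disjoint from $U_Q$. Hence it is disjoint from $\Lambda$, and $f$ maps it onto $K_j$ by (a).
\end{proof}

\subsection{Openness}\label{openness}

We call a point of $U$ \emph{ordinary} if it belongs neither to $\Lambda$ nor to any of the sets $\Sigma_Q$.

\begin{Lem}\label{ordinary}
Near an ordinary point, $f$ is open and is the composition of a non-degenerate mapping with a homeomorphism. In particular, $f$ is discrete near such a point.
\end{Lem}
\begin{proof}
All changes made in a cell, including those made in its descendants, take place in a compact subset of that cell. Moreover, the cells created from one cover form a locally finite family in the domain of that cover.

Let $x$ be ordinary. If $x$ lies in no cell, then $f=g_0$ near $x$, and $g_0$ is positive near $x$. Otherwise let $Q=Q_i$ be the smallest cell that contains $x$. If $x\in U_Q$, then $x$ lies in no child of $Q$. Hence $f=g_i$ near $x$, and $g_i$ is non-degenerate and positive there. If $x\notin U_Q$, then $x\notin\overline{U_Q}$, because $x\notin\Sigma_Q$. Hence $f=\phi_Q$ near $x$. Since the boundary of the pole of $Q$ lies in $U_Q$, Proposition \ref{join}(b) applies.
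\end{proof}

\begin{Prop}\label{open}
The mapping $f$ is open. No point of $\Lambda$ is isolated in its fiber.
\end{Prop}
\begin{proof}
By Lemma \ref{ordinary}, $f$ is open at ordinary points.

Let $x\in\Sigma_Q$. Then $x$ is not on the boundary of the pole of $Q$, so $\phi_Q$ is open at $x$. By Lemma \ref{limit}, $f$ follows and fills the box cover of $\phi_Q|U_Q$, and it agrees with $\phi_Q$ on $Q\setminus U_Q$. Hence $f$ is open at $x$ by Lemma \ref{glue}.

Let $x\in\Lambda$ and let $O$ be a neighbourhood of $x$. Choose a cell $Q$ with $x\in Q\subset O$, and let $Q'$ be the child of $Q$ that contains $x$. By Lemma \ref{limit}(b) and (T2), applied to $Q'$, the point $f(x)$ belongs to the open set $I_{Q'}$. This set is the union of the interiors of the boxes in the cover of $U_Q$. By Lemma \ref{limit}(c),
$$f(x)\in I_{Q'}\subset f(U_Q\setminus\Lambda)\subset f(O\setminus\{x\}).$$
Thus $f$ is open at $x$, and $O$ contains a second point of the fiber of $x$.
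\end{proof}

\subsection{Accumulation points of the fibers}\label{fibers}

In this section we show that the tree of cells has only finitely many branches over each point.

\begin{Prop}\label{few}
For every $y\in\R^n$, the set $f^{-1}\{y\}\cap\Lambda$ has at most $n$ points, and the set $f^{-1}\{y\}\cap\bigcup_Q\Sigma_Q$ is finite.
\end{Prop}
\begin{proof}
Suppose that $x_0,\ldots,x_n\in\Lambda$ are distinct points with the same image $y$. Choose pairwise disjoint cells $C_\nu\ni x_\nu$. Choose $i$ so large that all of them belong to $\{Q_1,\ldots,Q_i\}$.

Fix $\nu$, and let $Q_k$ be the largest cell with $x_\nu\in Q_k\subset C_\nu$ and $k>i$. Its parent is among $Q_1,\ldots,Q_i$. Hence $Q_k$ exists after step $i$, and $\partial K_{Q_k}\subset S_i(C_\nu)$. By Lemma \ref{limit}(b) and (T1),
$$y=f(x_\nu)\in N_{\eta_k}(\partial K_{Q_k})\subset N_{\eps_i}(S_i(C_\nu)).$$
This holds for every $\nu$, which contradicts \eqref{apart}.

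For the second claim, recall that $f=\phi_Q$ on $\Sigma_Q$. If $f^{-1}\{y\}$ meets $\Sigma_Q$, then $y\in H(T_Q)$ by \eqref{thin}. By \eqref{pigeon} this happens for at most $n$ cells $Q$. For each of them the intersection is finite, since $\phi_Q$ is discrete and $\Sigma_Q$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{limit}(c), $f$ follows and fills the given cover. By Proposition \ref{open}, $f$ is open, and it is not discrete because $\Lambda\neq\es$. An accumulation point of a fiber belongs to that fiber, and by Lemma \ref{ordinary} it is not ordinary. Thus (a) follows from Proposition \ref{few}.

We prove (c). Let $Q$ be a cell with pole $D$. By (T3) and \eqref{thin}, the open set $\Int D\setminus\overline{U_Q}$ is non-empty, and $f$ is a sense-reversing homeomorphism on it. Now let $O\subset U$ be a non-empty open set. If $O$ meets $\Lambda$, then $O$ contains a cell, and so $O\not\subset B_f$. If $O$ does not meet $\Lambda$, then it contains an ordinary point by Baire's theorem, since the sets $\Sigma_Q$ are closed and nowhere dense. In this case $O\not\subset B_f$ by Lemma \ref{ordinary}. Hence the closed set $B_f$ is nowhere dense.
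\end{proof}

\subsection{Proofs of the main theorems}\label{proofs}

We note that a subset of a manifold with only finitely many accumulation points is countable.

\begin{proof}[Proof of Theorem \ref{main}]
Let $U=(-1,1)^n$. By Lemma \ref{exist}, the identity of $U$ has a box cover with $2K_j\subset U$ for all $j$. Let $f$ be given by Theorem \ref{local}, and extend it by the identity. By Lemma \ref{glue}, $f$ is an open mapping of $\R^n$. Since $f$ follows and fills the cover, $f(U)=U$.

The fiber over a point outside $U$ is a single point. The fiber over a point of $U$ is a closed subset of $\R^n$ contained in $U$, and hence a compact subset of $U$. Thus (a) and (b) follow from Theorem \ref{local}.

The local degree of $f$ is locally constant on $\R^n\setminus B_f$. It equals $1$ outside $\overline U$ and $-1$ on some open subset of $U$. Hence $B_f$ separates $\R^n$, and so $\dim B_f\geq n-1$. Since $B_f$ is closed and nowhere dense, $\dim B_f=n-1$.
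\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Choose a locally finite cover of $M$ by non-empty open sets $W_1,W_2,\ldots$ such that each $\overline{W_i}$ is a compact subset of a coordinate neighbourhood and $\phi(\overline{W_i})$ lies in a coordinate neighbourhood $N_i\approx\R^n$ of $N$. After decreasing $\eps$, we may assume that every mapping $\eps$-close to $\phi$ sends $\overline{W_i}$ into $N_i$, for all $i$.

Put $\phi_0=\phi$. Suppose that $\phi_{i-1}$ is light, open and $\eps$-close to $\phi$. By Lemma \ref{exist}, the restriction $\phi_{i-1}|W_i$, read in coordinates, has box covers with arbitrarily small boxes. By Theorem \ref{local} and Lemma \ref{glue}, there is an open mapping $\phi_i\colon M\to N$ which agrees with $\phi_{i-1}$ outside $W_i$, whose restriction to $W_i$ has countable fibers, and which satisfies
$$d(\phi_i(x),\phi_{i-1}(x))<2^{-i-1}\eps(x)\quad\text{for all }x\in M.$$
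Every non-empty relatively open subset of a non-degenerate continuum is uncountable. Hence a non-degenerate continuum in a fiber of $\phi_i$ would miss $W_i$, and so it would lie in a fiber of $\phi_{i-1}$. Therefore $\phi_i$ is light, and the induction continues.

Since the cover $(W_i)$ is locally finite, the sequence $(\phi_i)$ is eventually constant near each point. Its limit $\psi$ is open and $\eps/2$-close to $\phi$. The sets $W_i\setminus\bigcup_{k>i}W_k$ cover $M$, and $\psi=\phi_i$ on the $i$-th of them. Hence $\psi$ has countable fibers, and in particular it is light.

Finally, we apply the same step once more, to $\psi$ and $W_1$, with an error less than $\eps/2$. The resulting mapping $f$ is open, has countable fibers and is $\eps$-close to $\phi$. By Theorem \ref{local}(b), it is not discrete.
\end{proof}

\begin{Rem}
The assumption $n\geq3$ was used in two ways. Arcs in general position are disjoint, which keeps the cells apart in Proposition \ref{assemble}. A simple branch point is not isolated in the branch set, which allows one transposition to serve a whole panel in Proposition \ref{join}. Both fail for surfaces, as they must by Sto\"ilow's theorem.
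\end{Rem}

\end{document}
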